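\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

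\title{Solvability of higher-order SPDEs without coercivity:\\ well-posedness by conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonlinear systems of stochastic PDEs of order $2m$, with $m$ odd, at the endpoint where the stochastic coercivity condition degenerates to an equality. The noise then preserves every Sobolev norm. We prove well-posedness under a condition on an average of the symbol of the remaining drift. For $m=1$ this condition can be void: every real nonlinear first-order system, hyperbolic or not, is locally well posed in Sobolev spaces once its components are transported by Brownian noises of different, arbitrarily small, intensities. For drifts of higher order it is an averaged Petrovskii condition, which for linear equations and sufficiently mixing noise is also necessary. Finally, a strong noise of the same kind keeps the solution of any quasilinear first-order system with at least two components smooth up to any prescribed time, with probability close to one.
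\end{abstract}

\section{Introduction}

Throughout, $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ satisfies the usual conditions and carries finitely many independent Wiener processes $w^k$. We study the Cauchy problem on $\T^n=\R^n/2\pi\Z^n$ for the $\R^N$-valued equation
\begin{equation}\label{eq:main}
\dd u=F[u]\,\dd t+\nu\sum_kB_ku\circ\dd w^k_t,\qquad F[u]=F(x,u,Du,\dots,D^\ell u).
\end{equation}
Here $F$ is smooth, $\nu>0$, and for $k=(r,j)$ with $1\le r\le d$, $1\le j\le n$,
\[
B_k=M_r\,D_j(-\Delta)^{(m-1)/2},
\]
where $m$ is odd and $M_1,\dots,M_d$ are real symmetric matrices. If $m=1$ and the $M_r$ are diagonal, each component of $u$ is transported by a Brownian motion. In It\^o form, \eqref{eq:main} is a system of order $2m$ with noise of order $m$:
\begin{equation}\label{eq:ito}
\dd u=\Big[-\frac{\nu^2}2\sum_rM_r^2(-\Delta)^mu+F[u]\Big]\dd t+\nu\sum_kB_ku\,\dd w^k_t .
\end{equation}

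The solvability of such equations is usually derived from coercivity. For a scalar equation with leading coefficients $A_{\alpha\beta}$ in the drift and $B^k_\alpha$ in the noise, the theory of Krylov and Rozovskii \cite{KR} requires
\begin{equation}\label{eq:coer}
2\sum_{|\alpha|=|\beta|=m}A_{\alpha\beta}\xi_\alpha\xi_\beta-\sum_k\Big|\sum_{|\alpha|=m}B^k_\alpha\xi_\alpha\Big|^2\ge\lambda\sum_{|\alpha|=m}|\xi_\alpha|^2,\qquad\lambda>0 .
\end{equation}
Wang and Du \cite{WD}, whose paper is our starting point, proved Schauder estimates in $p$-th mean and found that the right condition depends on the parity of $m$. For even $m$ the noise term in \eqref{eq:coer} must be multiplied by $p-1$. For odd $m$ the leading part of the noise is skew-adjoint, and \eqref{eq:coer} serves for all $p$. Related $p$-dependent conditions appear in \cite{BV,DLZ,GHV}.

Equation \eqref{eq:ito} is the endpoint of the odd case: the left side of \eqref{eq:coer} vanishes identically. For $F=0$ the evolution is unitary in every Sobolev space, so there is no smoothing. The classical results for $\lambda=0$ place the burden on the drift. They concern scalar second-order equations \cite{KR2} and systems modelled on symmetric hyperbolic ones \cite{GGK}. Without noise, a pointwise restriction on $F$ is unavoidable. A linear first-order system that is not hyperbolic is ill posed by the Lax--Mizohata theorem \cite{Lax,Miz}, and the same holds for nonlinear systems \cite{Met}. This paper asks which condition on $F$ is really needed when $\nu>0$.

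The answer involves only an average of the symbol. Let $a_\alpha[v]$ be the real $N\times N$ matrix $\partial F/\partial(D^\alpha u)$ evaluated along a function $v$. For a family $a=(a_\alpha)_{|\alpha|\le\ell}$ of real matrix functions, put
\[
L_a=\sum_{|\alpha|\le\ell}a_\alpha(x)D^\alpha,\qquad \bar L_a(\xi)=\sum_{|\alpha|\le\ell}(i\xi)^\alpha\int_{\T^n}a_\alpha(x)\,\dd x ,
\]
with normalised Lebesgue measure. Let $\cC$ be the algebra of complex matrices commuting with all $M_r$, and let $\Pi$ be the Hilbert--Schmidt orthogonal projection onto $\cC$. Our conditions are
\begin{align}
&\Pi a_\alpha(x)\text{ is symmetric for }|\alpha|=1,\ x\in\T^n,&&\text{when }m=\ell=1,\label{eq:AI}\\
&h_a(\xi):=\Pi\big(\bar L_a(\xi)+\bar L_a(\xi)^*\big)\le K\quad\text{for }\xi\in\Z^n,&&\text{when }m>\ell.\label{eq:AII}
\end{align}
If $d=1$ and $M_1$ is diagonal with distinct entries, then $\Pi$ extracts the diagonal, and \eqref{eq:AI} holds for \emph{every} $F$. If $\cC$ consists of scalars, then $\Pi X=N^{-1}(\tr X)I$, and \eqref{eq:AII} is Petrovskii's condition for the mean trace of the symbol. The following example shows the mechanism.

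\begin{example}\label{ex:CR}
On $\T$ consider
\[
\dd u_1=Du_2\,\dd t+\nu Du_1\circ\dd w_t,\qquad \dd u_2=-Du_1\,\dd t-\nu Du_2\circ\dd w_t .
\]
For $\nu=0$ these are the Cauchy--Riemann equations, and the mode $\xi$ can grow like $e^{|\xi|t}$. For $\nu>0$ and $\xi\neq0$, set $e=\E|\hat u(\xi)|^2$ and $y=-\E\operatorname{Im}\big(\overline{\hat u_1(\xi)}\hat u_2(\xi)\big)$. Then
\[
e'=4\xi y,\qquad y'=\xi e-2\nu^2\xi^2y,\qquad\text{hence}\qquad\Big(e+\frac{2y}{\nu^2\xi}\Big)'=\frac2{\nu^2}\,e .
\]
Since $|y|\le e/2$, the growth rate is bounded uniformly in $\xi$.
\end{example}

In higher order some condition must survive, whatever conservative translation-invariant noise is used.

\begin{lemma}\label{lem:trace}
Let $F[u]=L_au$ with smooth coefficients and even $\ell$. Suppose that
\[
\vartheta(\xi):=\sum_{|\alpha|=\ell}(i\xi)^\alpha\int_{\T^n}\tr a_\alpha(x)\,\dd x
\]
is positive for some $\xi\in\R^n$. Replace the $B_k$ in \eqref{eq:main} by any finite family of real skew-adjoint differential operators with constant coefficients. Then there are no $T,C_0>0$ such that every trigonometric polynomial $u_0$ gives rise to a weak solution with $\sup_{t\le T}\E\|u(t)\|_{L^2}^2\le C_0^2\|u_0\|_{L^2}^2$.
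\end{lemma}

If instead $\vartheta(\xi)<0$ for all $\xi\ne0$, then \eqref{eq:AII} holds when $\cC$ consists of scalars. The mean trace therefore decides whether such a noise can make the problem well posed. This is a counterpart for PDEs of the theorem of Arnold, Crauel and Wihstutz \cite{ACW} on stabilising a linear ODE by noise.

The closest earlier result known to us is due to Bernardi and Lanconelli \cite{BL}. They exhibit a linear weakly hyperbolic equation, well posed only in Gevrey classes, that becomes well posed in $C^\infty$ under a Stratonovich perturbation. Lototsky and Zhong \cite{LZ} give a mean-square criterion for linear systems with constant coefficients, the setting of Example~\ref{ex:CR}. Averaging by white-noise or irregular dispersion is studied in \cite{DT,CG}, and deterministic dispersion can compensate for localised backward diffusion in equations of KdV type \cite{AW,Akh}. The results on delayed blow-up by transport noise in \cite{FL,FGL} rely on viscosity, and the random diffusion of \cite{BNSW} does not preserve norms. We know of no earlier Sobolev well-posedness theorem for general non-hyperbolic nonlinear systems with norm-preserving noise.

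Our results have limits. The noise has constant coefficients, the Sobolev threshold is not optimised, and the case $\ell=m\ge3$ is not covered. For nonlinear equations and fixed $\nu$ we do not obtain global existence.

The proofs add to the Sobolev energy a quadratic form of negative order, whose It\^o correction cancels the unbounded part of the energy production. This combines the perturbed test function method \cite{PSV}, or It\^o--Tanaka trick \cite{FGP}, with a quasilinear modified energy as in \cite{HITW}. Example~\ref{ex:CR} shows that the cancellation is critical: the martingale created by the correction is exactly as large as the energy.

Section~2 states the main results. Section~3 proves the energy estimate for a model equation, and Section~4 deduces solvability. Section~5 treats strong noise. Section~6 proves the necessity of \eqref{eq:AII} and Lemma~\ref{lem:trace}.

\section{Notation and main results}

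We write $\jb\xi=(1+|\xi|^2)^{1/2}$ and $\|v\|_s^2=\sum_\xi\jb\xi^{2s}|\hat v(\xi)|^2$ for the norm of $H^s$. The $L^2$ product is $(\cdot,\cdot)$, and $P_R$ is the projection onto the frequencies $|\xi|\le R$. Solutions are real, but operators act on complex functions. Matrices carry the Hilbert--Schmidt norm. Since $\cC$ is closed under conjugation and transposition, $\Pi$ commutes with both. We fix
\[
\sigma=\frac n2+\ell+2,\qquad s_0=\sigma+\ell+2m .
\]

\begin{assumption}
One of the following holds.
\begin{itemize}
\item[(I)] $m=\ell=1$.
\item[(II)] $m>\ell\ge1$ and $M_1$ is invertible.
\end{itemize}
We say that $a$ \emph{satisfies $(A_K)$}, where $K\ge0$, if \eqref{eq:AI} holds in case (I), or \eqref{eq:AII} holds in case (II).
\end{assumption}

\begin{definition}
Let $\tau$ be a stopping time. A \emph{solution on $[0,\tau]$} is an adapted process, continuous in $H^{s_0}$ at finite times $t\le\tau$, that satisfies the integral form of \eqref{eq:ito}. A \emph{weak solution} of a linear equation is a continuous adapted $L^2$-valued process that satisfies the It\^o form in the sense of distributions.
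\end{definition}

Solutions are classical in $x$, because $H^{s_0}\subset C^{2m}$.

\begin{theorem}\label{thm:main}
Let $\cU\subsetneq\cU'$ be concentric open balls in $H^{s_0}$, and suppose that $a[v]$ satisfies $(A_K)$ for all $v\in\cU'$. Let $\nu\ge\nu_0>0$, $s\ge s_0$ and $u_0\in\cU\cap H^s$.
\begin{itemize}
\item[(i)] There are a stopping time $\tau>0$ and a solution $u$ of \eqref{eq:main} on $[0,\tau]$ with $u(0)=u_0$, such that $\tau$ is the first exit time of $u$ from $\cU$. The process $u$ is continuous in $H^s$. Any solution with the same initial value agrees with $u$ as long as both are defined.
\item[(ii)] For $p\ge2$ and $T>0$,
\[
\E\sup_{t\le\tau\wedge T}\|u(t)\|_s^p\le Ce^{CT}(1+\|u_0\|_s^p),
\]
where $C$ does not depend on $u_0$, $T$ or $\nu\ge\nu_0$.
\item[(iii)] If $u_0^i\to u_0$ in $H^s$ with $u^i_0\in\cU$, the corresponding solutions $(u^i,\tau^i)$ satisfy
\[
\E\sup_{t\le\tau\wedge\tau^i\wedge T}\|u^i(t)-u(t)\|_s^2\to0 .
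\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:first}
Let $\mu_1,\dots,\mu_N$ be distinct real numbers and let $F$ be any smooth real function. For every $s\ge n/2+6$ and $u_0\in H^s$, the system
\[
\dd u_i=F_i(x,u,Du)\,\dd t+\mu_i\sum_{j=1}^nD_ju_i\circ\dd w^j_t,\qquad i=1,\dots,N,
\]
has a unique maximal solution $u\in C([0,\tau_*);H^s)$ with $u(0)=u_0$. Here $\tau_*>0$ a.s., and $\sup_{t<\tau_*}\|u(t)\|_{n/2+6}=\infty$ on $\{\tau_*<\infty\}$. The solution depends continuously on $u_0$ in the sense of Theorem~\ref{thm:main}(iii).
\end{corollary}

For linear equations the condition is sharp, and it does not depend on the moment considered.

\begin{theorem}\label{thm:linear}
Let $F[u]=L_au$ with smooth coefficients.
\begin{itemize}
\item[(i)] If $(A_K)$ holds for some $K$, then every smooth $u_0$ gives rise to a unique global solution. It is smooth in $x$, and for all $s\in\R$ and $p\ge2$,
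\[
\E\sup_{t\le T}\|u(t)\|_s^p\le Ce^{CT}\|u_0\|_s^p .
\]
\item[(ii)] In case (II), let $\cC$ be commutative. Suppose there are $T,C_0,\epsilon_0>0$ such that every trigonometric polynomial $u_0$ gives rise to a weak solution with
\[
\PP\Big(\sup_{t\le T}\|u(t)\|_0\le C_0\|u_0\|_0\Big)\ge\epsilon_0 .
\]
Then $(A_K)$ holds for some $K$.
\end{itemize}
\end{theorem}

The algebra $\cC$ is commutative if $N=1$, if $M_1$ has distinct eigenvalues, or if the $M_r$ span the symmetric matrices. In the last case a strong noise also postpones blow-up.

\begin{theorem}\label{thm:strong}
Let $N\ge2$, let the $M_r$ span the real symmetric matrices, and let
\[
F[u]=\sum_{|\alpha|\le\ell,\ |\alpha|\ \mathrm{odd}}A_\alpha(u)D^\alpha u
\]
with arbitrary smooth real matrices $A_\alpha$. Fix $s\ge s_0$, $u_0\in H^s$ and $T,\epsilon>0$. Then, with probability tending to one as $\nu\to\infty$, the solution of \eqref{eq:main} exists on $[0,T]$ and
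\[
\sup_{t\le T}\sum_\xi\jb\xi^{2s}\Big||\hat u(t,\xi)|^2-|\hat u_0(\xi)|^2\Big|\le\epsilon .
\]
\end{theorem}

With $m=\ell=1$ this covers every system $\partial_tu=\sum_jA_j(u)D_ju$ with $N\ge2$. Thus a linear first-order noise without dissipation suppresses both Hadamard instability and shocks up to time $T$. Diagonal $M_r$ would not suffice, since they merely translate the solutions of uncoupled Burgers equations.

\begin{remark}
We give two further applications of Theorem~\ref{thm:main}.

(a) The two-layer shallow water equations lose hyperbolicity for a range of shears. In the variables $c_i=2\sqrt{gh_i}$ and $v_i$, with $i'$ denoting the other layer and $\gamma_i$ constants, they read
\[
\partial_tc_i+v_i\cdot Dc_i+\tfrac12c_i\operatorname{div}v_i=0,\qquad
\partial_tv_i+v_i\cdot Dv_i+\tfrac12c_iDc_i+\tfrac12\gamma_ic_{i'}Dc_{i'}=0 .
\]
Take $m=d=1$, and let $M_1$ act on the two layers as different scalars. Then $\Pi$ deletes the coupling terms and \eqref{eq:AI} holds. The stochastic system is locally well posed for every shear.

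(b) The equation $\dd u=\operatorname{div}\Phi(Du)\,\dd t+\nu\sum_jD_j\Delta u\circ\dd w^j_t$ is locally well posed near any $u_0\in H^{s_0}$ for which the quadratic form $\int\Phi'(Du_0)\,\dd x$ is positive definite. The diffusion may be backward on part of the torus.
\end{remark}

\section{Auxiliary estimates for the model equation}

We describe an operator $S$ by its matrix, $\widehat{Sv}(\xi)=\sum_\eta S(\xi,\eta)\hat v(\eta)$. By Young's inequality,
\begin{equation}\label{eq:young}
|S(\xi,\eta)|\le c(\xi-\eta)\quad\Longrightarrow\quad\|S\|_{L^2\to L^2}\le\sum_\zeta c(\zeta).
\end{equation}
The matrix of $L_a$ is $L_a(\xi,\eta)=\sum_\alpha\hat a_\alpha(\xi-\eta)(i\eta)^\alpha$, so $L_a(\xi,\xi)=\bar L_a(\xi)$. For real $a$ the function $\fa(\zeta)=\sum_\alpha|\hat a_\alpha(\zeta)|$ is even, and
\begin{equation}\label{eq:wiener}
\sum_\zeta\jb\zeta^{\ell+1}\fa(\zeta)\le C\|a\|_\sigma .
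\end{equation}
For a number $\varepsilon\in(0,1/2]$ fixed in Lemma~\ref{lem:hom}, let
\[
\Gamma=\big\{(\xi,\eta)\in\Z^n\times\Z^n:\ \eta\ne0,\ |\xi-\eta|\le\varepsilon\min(|\xi|,|\eta|)\big\}.
\]
This set is symmetric. On it $|\xi|$ and $|\eta|$ are comparable, and
\begin{equation}\label{eq:off}
\jb\xi+\jb\eta\le C\jb{\xi-\eta}\qquad\text{for }(\xi,\eta)\notin\Gamma .
\end{equation}

The symbol of $B_{(r,j)}$ is the skew-Hermitian matrix $b_{(r,j)}(\xi)=i\phi_j(\xi)M_r$, where $\phi(\xi)=|\xi|^{m-1}\xi$. On $N\times N$ matrices define
\[
\delta^k_{\xi\eta}X=Xb_k(\eta)-b_k(\xi)X,\qquad\cG_{\xi\eta}=-\frac12\sum_k(\delta^k_{\xi\eta})^2 .
\]
Then $[S,B_k]$ has matrix $\delta^k_{\xi\eta}S(\xi,\eta)$, and $\frac12\sum_k[[S,B_k],B_k]$ has matrix $-\cG_{\xi\eta}S(\xi,\eta)$. Each $\delta^k_{\xi\eta}$ is skew-adjoint. Hence $\cG_{\xi\eta}$ is self-adjoint, with quadratic form $\frac12\sum_k|\delta^k_{\xi\eta}X|^2$.

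\begin{lemma}\label{lem:hom}
For a suitable $\varepsilon$ there are linear maps $\cR_{\xi\eta}$, $(\xi,\eta)\in\Gamma$, such that for every matrix $X$
\begin{equation}\label{eq:R}
|\cR_{\xi\eta}X|\le C|\eta|^{-2\ell}|X|,\qquad|\delta^k_{\xi\eta}\cR_{\xi\eta}X|\le C|\eta|^{-\ell}|X|,
\end{equation}
and
\begin{align}
|X-\cG_{\xi\eta}\cR_{\xi\eta}X-\Pi X|&\le C|\xi-\eta|\,|\eta|^{-1}|X|&&\text{in case (I)},\label{eq:RI}\\
X-\cG_{\xi\eta}\cR_{\xi\eta}X&=\mathbf 1_{\{\xi=\eta\}}\Pi X&&\text{in case (II)}.\label{eq:RII}
\end{align}
\end{lemma}

\begin{proof}
We have $\cG_{\eta\eta}X=\frac12|\eta|^{2m}\sum_r[M_r,[M_r,X]]$. Its kernel is $\cC$, and it is at least $c|\eta|^{2m}$ on $\cC^\perp$. Let $\cG_{\eta\eta}^+$ vanish on $\cC$ and invert $\cG_{\eta\eta}$ on $\cC^\perp$. Then $\cG_{\eta\eta}\cG_{\eta\eta}^+=1-\Pi$.

In case (I) take $\varepsilon=1/2$ and $\cR_{\xi\eta}=\cG^+_{\eta\eta}$. On $\Gamma$ we have $\|\delta^k_{\xi\eta}\|\le C|\eta|$ and $\|\delta^k_{\xi\eta}-\delta^k_{\eta\eta}\|\le C|\xi-\eta|$. Therefore $\|\cG_{\xi\eta}-\cG_{\eta\eta}\|\le C|\xi-\eta||\eta|$, which gives \eqref{eq:R} and \eqref{eq:RI}.

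In case (II) let $(\xi,\eta)\in\Gamma$ with $\xi\ne\eta$. Work in an orthonormal eigenbasis of $M_1$, with eigenvalues $\mu_i\ne0$. The terms with $r=1$ give
\[
\sum_k|\delta^k_{\xi\eta}X|^2\ge\sum_{i,i'}|\mu_{i'}\phi(\eta)-\mu_i\phi(\xi)|^2|X_{ii'}|^2 .
\]
If $\mu_i\ne\mu_{i'}$, then $|\mu_{i'}\phi(\eta)-\mu_i\phi(\xi)|\ge(|\mu_i-\mu_{i'}|-C\varepsilon)|\eta|^m\ge c|\eta|^m$ for small $\varepsilon$. If $\mu_i=\mu_{i'}$, we use
\[
(\phi(\xi)-\phi(\eta))\cdot(\xi-\eta)\ge\tfrac12\big(|\xi|^{m-1}+|\eta|^{m-1}\big)|\xi-\eta|^2
\]
and $|\xi-\eta|\ge1$ to get $|\phi(\xi)-\phi(\eta)|\ge\frac12|\eta|^{m-1}$. As $m-1\ge\ell$, it follows that $\cG_{\xi\eta}\ge c|\eta|^{2\ell}$.

Put $\cR_{\xi\eta}=\cG_{\xi\eta}^{-1}$ for $\xi\ne\eta$ and $\cR_{\eta\eta}=\cG_{\eta\eta}^+$. Then \eqref{eq:RII} and the first bound in \eqref{eq:R} hold. The second follows from $\frac12\sum_k|\delta^k_{\xi\eta}\cR_{\xi\eta}X|^2\le|X|\,|\cR_{\xi\eta}X|$.
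\end{proof}

Let $T_a$ be the operator with matrix $\mathbf 1_\Gamma(\xi,\eta)L_a(\xi,\eta)$.

\begin{lemma}\label{lem:para}
\begin{itemize}
\item[(i)] $\|(L_a-T_a)v\|_0\le C\|a\|_\sigma\|v\|_0$. If $a$ is smooth, then $L_a-T_a$ is bounded on every $H^s$.
\item[(ii)] If $s\ge s_0$ and $v\in H^s$ stays in a bounded subset of $H^{s_0}$, then
\[
\|F[v]-T_{a[v]}v\|_{s+1}\le C(1+\|v\|_s).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:young}--\eqref{eq:off}.

For (ii) we use Bony's paralinearisation theorem (\cite{Bony}, \cite[Section~2.8]{BCD}). It states that for smooth $F$, $s'>0$ and non-integer $\varrho>0$,
\[
\Big\|F(x,U)-\sum_i\pi\big(\partial_{U_i}F(x,U)\big)U_i\Big\|_{s'+\varrho}\le C(\|U\|_{C^\varrho})(1+\|U\|_{s'}).
\]
The paraproduct $\pi(b)$ has matrix $\chi(\xi,\eta)\hat b(\xi-\eta)$ with $\chi$ bounded. Here $\jb\xi$ and $\jb\eta$ are comparable on the support of $\chi$, and $\chi=1$ when $|\xi-\eta|\le c|\eta|$ and $|\eta|\ge1/c$.

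Apply the theorem to $U=(D^\alpha v)_{|\alpha|\le\ell}$ with $s'=s-\ell$ and $\varrho=\ell+3/2$. It remains to estimate $\sum_\alpha\pi(a_\alpha)D^\alpha-T_a$ for $a=a[v]$. Its matrix is supported where $\jb\xi$ and $\jb\eta$ are comparable and at most $C\jb{\xi-\eta}$. By \eqref{eq:young} and \eqref{eq:wiener}, it maps $H^s$ to $H^{s+1}$ with norm at most $C\|a\|_\sigma$.
\end{proof}

A \emph{weight of order $s\in\R$} is a function $W(\xi)=\jb\xi^s\psi(|\xi|)$, where $\psi$ is concave and nondecreasing with $1\le\psi(r)\le1+r$. We also write $W$ for the Fourier multiplier, and put $\|v\|_W=\|Wv\|_0$. Then $\|v\|_s\le\|v\|_W\le2\|v\|_{s+1}$. Since $\psi(r)/r$ is nonincreasing,
\begin{equation}\label{eq:W}
\Big|\frac{W(\xi)}{W(\eta)}-1\Big|\le C_s\frac{|\xi-\eta|}{|\eta|}\qquad\text{on }\Gamma .
\end{equation}

Our model equation is
\begin{equation}\label{eq:model}
\dd v=(PT_av+f)\,\dd t+\nu\sum_kB_kv\circ\dd w^k_t,\qquad v=Pv,
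\end{equation}
where $P$ is the identity or one of the $P_R$. It is understood in It\^o form, as in \eqref{eq:ito}.

\begin{proposition}\label{prop:energy}
Let $\nu\ge\nu_0>0$, let $W$ be a weight of order $s$, and let $\tau$ be a stopping time. Assume the following on $[0,\tau]$.
\begin{itemize}
\item[(a)] The coefficients form a real It\^o process in $H^\sigma$, $\dd a=a^0\,\dd t+\sum_ka^k\,\dd w^k_t$. Each $a(t)$ satisfies $(A_K)$, and
\[
\|a\|_\sigma+\nu^{-2}\|a^0\|_\sigma+\nu^{-1}\sum_k\|a^k\|_\sigma\le K .
\]
\item[(b)] The adapted process $v$ solves \eqref{eq:model} with $v(0)$ deterministic, and $Wv$ is continuous in $H^{2m}$.
\item[(c)] $\|f\|_W\le K\|v\|_W+\theta$ for a constant $\theta\ge0$.
\end{itemize}
Then for $p\ge2$ and $T>0$,
\[
\E\sup_{t\le\tau\wedge T}\|v(t)\|_W^p\le Ce^{CT}\big(\|v(0)\|_W^p+\theta^p\big).
\]
The constant $C$ depends only on $K,p,s,\nu_0,n,N,m,\ell$ and the $M_r$.
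\end{proposition}

\begin{proof}
Put $z=Wv$, $g=Wf$, $\tilde T_a=WT_aW^{-1}$ and $Z_a=\tilde T_a+\tilde T_a^*$. The matrices of $\tilde T_a$ and $Z_a$ are supported in $\Gamma$ and bounded by $C\fa(\xi-\eta)|\eta|^\ell$. Since $W$ commutes with $P$ and $B_k$,
\[
\dd z=y\,\dd t+\nu\sum_kB_kz\circ\dd w^k_t,\qquad y=P\tilde T_az+g,\qquad\|y\|_{-\ell}\le C(\|z\|_0+\theta).
\]

\textbf{Step 1.} The corrector. For $\Lambda\ge1$ define
\[
S_a(\xi,\eta)=\nu^{-2}\,\mathbf 1_\Gamma(\xi,\eta)\,\mathbf 1_{\{|\eta|\ge\Lambda\}}\,\cR_{\xi\eta}Z_a(\xi,\eta).
\]
This is real-linear in $a$. By \eqref{eq:R}, \eqref{eq:young} and \eqref{eq:wiener}, for every real $a\in H^\sigma$, whether or not it satisfies $(A_K)$,
\begin{equation}\label{eq:S}
\|S_a\|_{H^{-\ell}\to L^2}+\|S_a\|_{L^2\to H^\ell}+\Lambda^\ell\|S_a\|_{L^2\to L^2}+\|[S_a,B_k]\|_{L^2\to L^2}\le C\nu^{-2}\|a\|_\sigma ,
\end{equation}
with $C$ independent of $\Lambda$. Fix $\Lambda$ so large that $\|S_a\|_{L^2\to L^2}\le1/2$ whenever $\|a\|_\sigma\le K$ and $\nu\ge\nu_0$.

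\textbf{Step 2.} The cancellation. Let $Y=Z_a+\frac{\nu^2}2\sum_k[[S_a,B_k],B_k]$ with $a=a(t)$. We claim that
\begin{equation}\label{eq:Y}
\re(Yz,z)\le C\|z\|_0^2 .
\end{equation}
Write $\zeta=\xi-\eta$. The entries of $Y$ with $|\eta|<\Lambda$ are at most $C\Lambda^\ell\fa(\zeta)$, so they form a bounded operator. For $(\xi,\eta)\in\Gamma$ with $|\eta|\ge\Lambda$ we have $Y(\xi,\eta)=(1-\cG_{\xi\eta}\cR_{\xi\eta})Z_a(\xi,\eta)$.

In case (II), \eqref{eq:RII} shows that these entries vanish unless $\xi=\eta$. On the diagonal the weight cancels, and $Y(\xi,\xi)=h_a(\xi)\le K$. This proves \eqref{eq:Y}.

In case (I), \eqref{eq:RI} gives $|Y(\xi,\eta)-\Pi Z_a(\xi,\eta)|\le C|\zeta|\fa(\zeta)$. Let $a_j$ be the coefficient of $D_j$. By \eqref{eq:W} and the reality of $a$,
\[
Z_a(\xi,\eta)=i\sum_j\Big(\eta_j\,\hat a_j(\zeta)-\xi_j\,\widehat{a_j^{\mathsf T}}(\zeta)\Big)+O\big(\jb\zeta\fa(\zeta)\big).
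\]
By \eqref{eq:AI}, $\Pi a_j^{\mathsf T}=\Pi a_j$. Hence $|\Pi Z_a(\xi,\eta)|\le C\jb\zeta\fa(\zeta)$, and \eqref{eq:Y} follows from \eqref{eq:young} and \eqref{eq:wiener}.

\textbf{Step 3.} The modified energy. Set
\[
\cE=\theta^2+\|z\|_0^2+\re(S_az,z).
\]
This is comparable to $\theta^2+\|z\|_0^2$. The map $(a,z,z')\mapsto(S_az,z')$ is a bounded real-trilinear form on $H^\sigma\times L^2\times L^2$, so It\^o's formula applies. Using $B_k^*=-B_k$ and $Pz=z$, we get $\dd\cE=\beta_0\,\dd t+\sum_k\beta_k\,\dd w^k_t$, where
\begin{align*}
\beta_0&=\re\Big[(Yz,z)+2(g,z)+(S_ay,z)+(S_az,y)+(S_{a^0}z,z)+\nu\sum_k\big([S_{a^k},B_k]z,z\big)\Big],\\
\beta_k&=\re\big((\nu[S_a,B_k]+S_{a^k})z,z\big).
\end{align*}
By \eqref{eq:S}, \eqref{eq:Y}, (a) and (c), we have $\beta_0\le C\cE$ and $|\beta_k|\le C\cE$, uniformly in $\nu\ge\nu_0$.

Thus, for large $C'$, the process $X_t=e^{-C't}\cE_t^p$ stopped at $\tau$ is a nonnegative local supermartingale. The maximal inequality $\PP(\sup_tX_t>r)\le X_0/r$ gives $\E\sup_tX_t^{1/2}\le2X_0^{1/2}$, which is the assertion.
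\end{proof}

\section{Sobolev estimates and the solvability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $R$ so large that $P_Ru_0\in\cU$, let $u^R$ solve the finite-dimensional equation
\[
\dd u^R=P_RF[u^R]\,\dd t+\nu\sum_kB_ku^R\circ\dd w^k_t,\qquad u^R(0)=P_Ru_0,
\]
up to its exit time $\tau_R$ from $\cU'$.

\textbf{Step 1.} The coefficients. Let $u$ and $\tilde u$ be Galerkin solutions, or solutions of \eqref{eq:main}, stopped while both are in $\overline{\cU'}$. They are It\^o processes in $H^{s_0-2m}=H^{\sigma+\ell}$, with drift bounded by $C\nu^2$ and diffusion bounded by $C\nu$. Since $\sigma>n/2$, the map $v\mapsto a[v]$ is smooth from $H^{\sigma+\ell}$ to $H^\sigma$, with derivatives bounded on bounded sets. Moreover, $(A_K)$ is a closed convex condition on $a$. By It\^o's formula, the processes
\[
a[u]\qquad\text{and}\qquad\bar a=\int_0^1a[ru+(1-r)\tilde u]\,\dd r
\]
therefore satisfy hypothesis (a) of Proposition~\ref{prop:energy}, after enlarging $K$. Note that $F[u]-F[\tilde u]=L_{\bar a}(u-\tilde u)$.

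\textbf{Step 2.} Uniform estimates. Let $W$ be a weight of order $s$. Then $u^R$ solves \eqref{eq:model} with $a=a[u^R]$, $P=P_R$ and $f=P_R(F[u^R]-T_au^R)$. Lemma~\ref{lem:para}(ii) gives $\|f\|_W\le C(1+\|u^R\|_W)$. Hence
\begin{equation}\label{eq:high}
\E\sup_{t\le\tau_R\wedge T}\|u^R\|_W^p\le Ce^{CT}(1+\|u_0\|_W^p).
\end{equation}
For $R'>R$, the difference $v=u^{R'}-u^R$ solves \eqref{eq:model} with coefficients $\bar a$, projection $P=P_{R'}$, and
\[
f=P(L_{\bar a}-T_{\bar a})v+(P-P_R)F[u^R].
\]
Here $\|f\|_0\le C\|v\|_0+CR^{-1}$ and $\|v(0)\|_0\le CR^{-1}$. Proposition~\ref{prop:energy} with $W=1$ gives
\begin{equation}\label{eq:low}
\E\sup_{t\le\tau_R\wedge\tau_{R'}\wedge T}\|u^{R'}-u^R\|_0^2\le Ce^{CT}R^{-2}.
\end{equation}

Every compact subset of $H^s$ is bounded in $\|\cdot\|_W$ for some weight of order $s$ with $\psi(\infty)=\infty$. Indeed, choose integers $0=r_0<r_1<\cdots$ with nondecreasing gaps such that $\|(1-P_{r_i})v\|_s\le2^{-i}$ on the set for $i\ge1$. Then let $\psi$ be piecewise linear with $\psi(r_i)=1+i$. For all $r>0$,
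\begin{equation}\label{eq:interp}
\|v\|_s^2\le\jb r^{2s}\|v\|_0^2+\psi(r)^{-2}\|v\|_W^2 .
\end{equation}
Take such a weight for $\{u_0\}$. Then \eqref{eq:high}--\eqref{eq:interp} yield
\[
\lim_{R,R'\to\infty}\E\sup_{t\le\tau_R\wedge\tau_{R'}\wedge T}\|u^{R'}-u^R\|_s^2=0 .
\]

\textbf{Step 3.} Existence. We pass to the limit by a Cauchy argument up to stopping times, in the spirit of \cite{GZ}. Choose a subsequence, denoted $(u^{(i)},\tau_{(i)})$, such that
\[
d_i=\sup_{t\le\tau_{(i)}\wedge\tau_{(i+1)}\wedge i}\|u^{(i+1)}-u^{(i)}\|_s
\]
satisfies $\E d_i\le2^{-i}$. Then $\sum_id_i<\infty$ a.s. Let $v_*$ be the centre of the balls, and let $\rho$ and $\rho+3\delta$ be their radii.

Fix a sample and $T>0$, and take $i_0\ge T$ with $\sum_{i\ge i_0}d_i<\delta$. Let $t_0$ be the first time at which $\|u^{(i_0)}-v_*\|_{s_0}=\rho+2\delta$, or $T$ if that is earlier. We claim that $\tau_{(i)}>t_0$ for all $i\ge i_0$. If this holds for the indices $i_0,\dots,i$, then $u^{(i+1)}$ stays at distance less than $\delta$ from $u^{(i_0)}$ on $[0,t_0\wedge\tau_{(i+1)}]$. It therefore cannot reach $\partial\cU'$, and the claim follows by induction.

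Thus $u^{(i)}$ converges in $C([0,t_0];H^s)$ to a limit $u$, and either $t_0=T$ or $u(t_0)\notin\overline\cU$. As $T$ is arbitrary, $u$ is defined up to its first exit time $\tau>0$ from $\cU$, and $\tau\wedge T<\tau_{(i)}$ for large $i$. This is a stopping time, because up to a null set
\[
\{\tau>t\}=\Big\{\limsup_i\sup_{t'\le t}\|u^{(i)}(t'\wedge\tau_{(i)})-v_*\|_{s_0}<\rho\Big\}.
\]
The integrands in the Galerkin equations, stopped at $\tau\wedge\tau_{(i)}$, converge boundedly in $L^2$. Hence $u$ solves \eqref{eq:ito} on $[0,\tau]$. Fatou's lemma and \eqref{eq:high} give, for every weight of order $s$,
\begin{equation}\label{eq:high2}
\E\sup_{t\le\tau\wedge T}\|u\|_W^p\le Ce^{CT}(1+\|u_0\|_W^p),
\end{equation}
with $C$ independent of $\nu\ge\nu_0$. This includes (ii).

\textbf{Step 4.} Uniqueness and continuity. Let $u,\tilde u$ be two solutions, and let $\tau'$ be a stopping time up to which both are defined and lie in $\overline{\cU'}$. Their difference solves \eqref{eq:model} with $P=1$ and $f=(L_{\bar a}-T_{\bar a})(u-\tilde u)$. Therefore
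\[
\E\sup_{t\le\tau'\wedge T}\|u-\tilde u\|_0^2\le Ce^{CT}\|u(0)-\tilde u(0)\|_0^2 .
\]
If the initial values agree, $\tilde u$ equals $u$ until it reaches $\partial\cU'$, which it cannot do before $\tau$. This completes (i). For (iii), choose a weight for the compact set $\{u_0,u_0^1,u_0^2,\dots\}$ and combine the last estimate with \eqref{eq:high2} and \eqref{eq:interp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:first}]
Take $m=\ell=d=1$, $\nu=1$ and $M_1=\operatorname{diag}(\mu_1,\dots,\mu_N)$. Then $s_0=n/2+6$, and $\Pi a_\alpha$ is real and diagonal. So $(A_0)$ holds on every ball. Apply Theorem~\ref{thm:main} to balls centred at $0$ with radii tending to infinity, and let $\tau_*$ be the limit of the exit times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}(i)]
Theorem~\ref{thm:main} gives a solution, smooth in $x$, up to the exit time from any large ball. By Lemma~\ref{lem:para}(i), Proposition~\ref{prop:energy} applies with $a^0=a^k=0$, $f=(L_a-T_a)u$, $\theta=0$ and $W=\jb\xi^s$. Its constant does not depend on the ball. The case $s=s_0$ shows that the exit times tend to infinity, and the estimate follows for every $s$.
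\end{proof}

\section{Long-time existence for strong noise}

In this section we prove Theorem~\ref{thm:strong} by an averaging argument of Khasminskii's type \cite{Kh}. Here $\Pi X=N^{-1}(\tr X)I$, so \eqref{eq:AI} is automatic. In case (II), the only coefficient of even order in $a[v]$ is the one of order zero. Hence $h_{a[v]}$ does not depend on $\xi$ and is bounded on balls. So Theorem~\ref{thm:main} applies to
\[
\cU=\{v:\|v\|_{s_0}<\rho\},\qquad\rho=\|u_0\|_{s_0}+1 .
\]
Let $\nu\ge1$, and let $(u,\tau)$ be the corresponding solution.

Fix $\xi_0\in\Z^n$. The noise does not change $|\hat u(\xi_0)|$, so
\[
\dd|\hat u(t,\xi_0)|^2=g(u(t))\,\dd t,\qquad g(v)=2\re\big(\widehat{F[v]}(\xi_0)\cdot\overline{\hat v(\xi_0)}\big).
\]
The set $\overline\cU$ is compact in $L^2$, and by interpolation $g$ is continuous on it for the $L^2$ norm. Let $\varpi$ be a modulus of continuity of $g$ in this norm.

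The reflection $\check v(x)=v(-x)$ conjugates all Fourier coefficients of a real function. Since only odd derivatives occur in $F$, we have $F[\check v]=-F[v]^\vee$. Therefore
\begin{equation}\label{eq:odd}
g(\check v)=-g(v).
\end{equation}
Let $U^\nu(t,t')$ be the propagator of \eqref{eq:main} with $F=0$. It is a Fourier multiplier by unitary matrices, and it preserves $\overline\cU$.

\begin{lemma}\label{lem:erg}
For every $h>0$,
\[
\lim_{\nu\to\infty}\ \sup_{v\in\overline\cU}\ \E\Big|\int_0^hg\big(U^\nu(t,0)v\big)\,\dd t\Big|=0 .
\]
\end{lemma}

\begin{proof}
On $\overline\cU$, the function $g$ is the uniform limit of $g\circ P_R$, and $P_R$ commutes with $U^\nu$. So we may work in the finite-dimensional real space $V=P_RL^2$. By the Weierstrass theorem and antisymmetrisation, we may also replace $g$ by a polynomial on $V$ that satisfies \eqref{eq:odd}.

Let $X_k$ be differentiation along the vector field $v\mapsto B_kv$, acting on polynomials of degree at most $\deg g$. Since $B_k$ generates rotations of $V$, each $X_k$ is skew-adjoint for the standard Gaussian measure. Hence
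\[
g=g_0+\tfrac12\sum_kX_k^2\varphi ,
\]
where $\varphi$ is a polynomial and $g_0$ is the orthogonal projection of $g$ onto $\bigcap_k\ker X_k$. The reflection is orthogonal and anticommutes with each $B_k$, because $m$ is odd. It therefore preserves this kernel, and $g_0(\check v)=-g_0(v)$.

We show that $g_0=0$. Let $E$ contain one point from each pair $\pm\xi$ with $0<|\xi|\le R$, so that $V=\R^N\times(\mathbb C^N)^E$. The polynomial $g_0$ is invariant under the Lie algebra $\mathfrak g$ generated by the $B_k$. This algebra contains the multipliers $i\phi_j(\xi)Y$ for all real symmetric $Y$.

Commutators of traceless symmetric matrices span the antisymmetric matrices. Commutators of antisymmetric with symmetric matrices span the traceless symmetric ones. By induction on the degree, $\mathfrak g$ thus contains
\begin{itemize}
\item $q(\phi(\xi))Y$, for $Y$ real antisymmetric and $q$ an even real polynomial with $q(0)=0$;
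\item $iq(\phi(\xi))Y$, for $Y$ real traceless symmetric and $q$ an odd real polynomial.
\end{itemize}
The points $\pm\phi(\xi)$, $\xi\in E$, are distinct and nonzero. So a polynomial $q$ of either kind can take arbitrary values on $\phi(E)$. Hence $\mathfrak g\supset\bigoplus_{\xi\in E}\mathfrak{su}(N)$.

For $N\ge2$ the group $SU(N)$ is transitive on the spheres of $\mathbb C^N$. It follows that $g_0(v)$ depends only on $\hat v(0)$ and the numbers $|\hat v(\xi)|$. The reflection does not change these, so $g_0=-g_0=0$.

With $v_t=U^\nu(t,0)v$, It\^o's formula now gives
\[
\int_0^hg(v_t)\,\dd t=\nu^{-2}\big(\varphi(v_h)-\varphi(v)\big)-\nu^{-1}\sum_k\int_0^hX_k\varphi(v_t)\,\dd w^k_t .
\]
The right side is $O(\nu^{-1})$ in $L^1(\Omega)$, uniformly on $V\cap\overline\cU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Divide $[0,T]$ into intervals $[t_i,t_{i+1}]$ of length $h$. For $t_i\le t\le t_{i+1}\wedge\tau$, variation of constants in each Fourier mode gives
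\[
\|u(t)-U^\nu(t,t_i)u(t_i)\|_0\le Ch ,
\]
with $C$ independent of $\nu$. Consequently
\[
\sup_{t\le\tau\wedge T}\Big||\hat u(t,\xi_0)|^2-|\hat u_0(\xi_0)|^2\Big|\le Ch+T\varpi(Ch)+\sum_i\mathbf 1_{\{t_i<\tau\}}\Big|\int_{t_i}^{t_{i+1}}g\big(U^\nu(t,t_i)u(t_i)\big)\,\dd t\Big| .
\]
The process $U^\nu(\cdot,t_i)$ is independent of $\mathcal F_{t_i}$. By Lemma~\ref{lem:erg}, the expectation of the last sum tends to zero as $\nu\to\infty$. Letting $h\to0$ afterwards, we see that the left side tends to zero in $L^1(\Omega)$.

This holds for each $\xi_0$. Choose a weight of order $s$ with $\psi(\infty)=\infty$ and $\|u_0\|_W<\infty$. Then \eqref{eq:high2} controls the high frequencies uniformly in $\nu$, and we obtain
\[
\lim_{\nu\to\infty}\E\sup_{t\le\tau\wedge T}\sum_\xi\jb\xi^{2s}\Big||\hat u(t,\xi)|^2-|\hat u_0(\xi)|^2\Big|=0 .
\]
On $\{\tau\le T\}$, the sum at $t=\tau$ is at least $\rho^2-\|u_0\|_{s_0}^2\ge1$. Hence $\PP(\tau\le T)\to0$, and the theorem follows.
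\end{proof}

\section{Proofs of Theorem~\ref{thm:linear}(ii) and Lemma~\ref{lem:trace}}

\begin{proof}[Proof of Theorem~\ref{thm:linear}(ii)]
Suppose that $(A_K)$ fails for every $K$. Then along a sequence of frequencies $\xi_0$ with $|\xi_0|\to\infty$, the largest eigenvalue $\kappa$ of $h_a(\xi_0)$ tends to $+\infty$. All constants below are independent of $\xi_0$.

The spectral projection $Q_0$ for $\kappa$ is a polynomial in $h_a(\xi_0)$, so it belongs to $\cC$. Let $Q$ be the operator whose only nonzero entry is $Q(\xi_0,\xi_0)=Q_0$. It commutes with every $B_k$. Take $u_0=\sqrt2\,\re(e^{i\xi_0\cdot x}e_0)$, where $e_0$ is a unit vector in the range of $Q_0$. Then $\|u_0\|_0=1$, and $y=(Qu,u)$ satisfies
\[
y(0)=\tfrac12,\qquad\dd y=(Zu,u)\,\dd t,\qquad Z=QL_a+L_a^*Q .
\]
We have $|Z(\xi,\eta)|\le C\fa(\xi-\eta)(\jb\xi+\jb\eta)^\ell$. By \eqref{eq:off}, the entries outside $\Gamma$ form a bounded operator.

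Since $\cC$ is a $*$-algebra, $\Pi$ commutes with left and right multiplication by $Q_0$. Since $\cC$ is commutative,
\[
\Pi Z(\xi_0,\xi_0)=Q_0\,\Pi\bar L_a(\xi_0)+\big(\Pi\bar L_a(\xi_0)\big)^*Q_0=Q_0h_a(\xi_0)=\kappa Q_0 .
\]
The other diagonal entries of $Z$ vanish.

Put $S(\xi,\eta)=\nu^{-2}\mathbf 1_\Gamma(\xi,\eta)\cR_{\xi\eta}Z(\xi,\eta)$. This matrix has finitely many nonzero entries, so It\^o's formula applies to $(Su,u)$ for a weak solution. By \eqref{eq:R}, the operators $S:H^{-\ell}\to L^2$, $S:L^2\to H^\ell$ and $[S,B_k]:L^2\to L^2$ are uniformly bounded, and $\|S\|_{L^2\to L^2}\le C|\xi_0|^{-\ell}$. Computing as in Proposition~\ref{prop:energy} and using \eqref{eq:RII}, we get
\[
\dd\big(y+\re(Su,u)\big)=(\kappa y+\beta_0)\,\dd t+\sum_k\beta_k\,\dd w^k_t,\qquad|\beta_0|+\sum_k|\beta_k|\le C\|u\|_0^2 .
\]

Stop at the first time $\|u\|_0$ exceeds $C_0$. By Doob's inequality there is $t_0\in(0,T]$, independent of $\xi_0$, with the following property. With probability greater than $1-\epsilon_0$, the stopped integrals of $\beta_0$ and of the $\beta_k$ together stay below $1/8$ in absolute value on $[0,t_0]$. So for large $|\xi_0|$ there is an event of positive probability on which, for $t\le t_0$,
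\[
\|u(t)\|_0\le C_0\qquad\text{and}\qquad y(t)\ge\frac14+\kappa\int_0^ty(t')\,\dd t' .
\]
On this event $C_0^2\ge y(t_0)\ge\frac14e^{\kappa t_0}$, which is impossible for large $\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
Suppose that $T$ and $C_0$ exist. By linearity the assumed estimate extends to complex data. By homogeneity and continuity, $\vartheta(\xi_*)>0$ for some $\xi_*\in\Z^n$.

Fix $A>0$ and a large integer $J$, and then take an integer $R\ge J$ large depending on both. Let $P$ be the projection onto the frequencies with $|\xi-R\xi_*|_\infty\le J$. Its rank is $q=N(2J+1)^n$. Let $\chi$ be the Fourier multiplier
\[
\chi(\xi)=\min\big\{1,\ J^{-1/2}(J-|\xi-R\xi_*|_\infty)_+\big\}.
\]
The constants $c$ and $C$ below do not depend on $A$, $J$ or $R$.

Let $\Psi(t,t')$ be the propagator of $\dd z=PL_aPz\,\dd t+\nu\sum_kB_kz\circ\dd w^k_t$ on the range of $P$, and set $t_1=AR^{-\ell}\le T$. Since the noise is skew-adjoint and $\|PL_aP\|\le CR^\ell$, almost surely
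\[
\|\Psi(t,t')\|\le e^{CA}\qquad\text{for }0\le t'\le t\le t_1 .
\]
The traces of the $B_k$ on the range of $P$ are imaginary. So Liouville's formula gives, for large $R$,
\[
|\det\Psi(t_1,0)|=\exp\big(t_1\re\tr(PL_aP)\big)\ge e^{cAq},\qquad c=\frac{\vartheta(\xi_*)}{2N}.
\]
By the inequality of arithmetic and geometric means, $q^{-1/2}\|\Psi(t_1,0)\|_{\rm HS}\ge e^{cA}$. We have $\chi=1$ on all but a fraction $CJ^{-1/2}$ of the frequencies in the box. Therefore
\begin{equation}\label{eq:HS}
q^{-1/2}\|\Psi(t_1,0)\chi\|_{\rm HS}\ge e^{cA}-Ce^{CA}J^{-1/4}.
\end{equation}

On the other hand, let $u$ be the solution starting from a unit vector $u_0$ in the range of $P$. Then $z=\chi u$ solves the equation defining $\Psi$ with the additional drift $P[\chi,L_a]u$. The symbol $\chi$ is Lipschitz with constant $J^{-1/2}$, so \eqref{eq:young} gives
\[
\|P[\chi,L_a]\|_{L^2\to L^2}\le CR^\ell J^{-1/2}.
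\]
Variation of constants and the assumed estimate yield
\[
\big(\E\|\Psi(t_1,0)\chi u_0\|_0^2\big)^{1/2}\le C_0\big(1+CAe^{CA}J^{-1/2}\big).
\]
Square this, sum over an orthonormal basis of the range of $P$, and compare with \eqref{eq:HS}. Letting $J\to\infty$ gives $e^{cA}\le C_0$. This is false for large $A$, and the lemma is proved.
\end{proof}

\end{document}
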